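# A surgery exact sequence for the stable class of a manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stable class of a closed smooth $2q$-manifold $M$ consists of the manifolds that become diffeomorphic to $M$ when the same number of copies of $S^q\times S^q$ is added to both. Kreck's modified surgery tells stable classes apart by bordism theory. We classify the manifolds within a stable class, for every $q\geq 3$ and every fundamental group. The answer is a surgery exact sequence involving the Wall form of $M$, an odd-dimensional $L$-group and the action of a bordism group.

The proof refines Kreck's obstruction to a functor that classifies modified surgery problems bijectively. Such a refinement was predicted by Conway, Crowley, Powell and Sixt. We deduce that extended intersection forms classify stably diffeomorphic $4k$-manifolds up to Wall realisation, over any fundamental group, under a projectivity hypothesis on the normal type. This extends Nagy's simply-connected theorem and proves a conjecture of Conway, Crowley, Powell and Sixt, whose infinite homotopy stable classes we compute exactly. The general results also hold for topological $4$-manifolds with good fundamental group.

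## 1. Introduction

Write $W_g=\#_g(S^q\times S^q)$. Closed, connected, smooth $2q$-manifolds $M$ and $N$ are *stably diffeomorphic* if $M\# W_g\cong N\# W_g$ for some $g$. The *stable class* $\mathcal S^{\rm st}(M)$ is the set of diffeomorphism classes of such $N$. The *homotopy stable class* $\mathcal S_h^{\rm st}(M)$ is the set of their homotopy types.

Kreck's approach [Kre99] to the classification of even-dimensional manifolds has two steps. The first is to list the stable classes, which he reduced to a bordism problem. The second is to list the manifolds in each stable class, and this is our subject.

Stable classes can be large. Kreck and Schafer [KS84] found stably diffeomorphic $4k$-manifolds with finite fundamental group that are not homotopy equivalent. Arbitrarily large families were constructed in [CCPS23] and [HN24]. Conway, Crowley, Powell and Sixt [CCPS24] found infinite homotopy stable classes in dimensions $4k\geq 8$, and Hofmann and Nicholson [HoN26] have now done so in dimension four.

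Upper bounds have been harder to obtain. Cancellation theorems [HK93, Kre99, CS11] show, for suitable fundamental groups, that the stable class is a point when $M$ already splits off enough copies of $S^q\times S^q$. Nagy [Nag24] determined the stable class of a simply-connected $4k$-manifold whose normal type has free middle homology. For general fundamental groups, Kreck's obstruction is known to be surjective [CCPS24, Theorem 1.3]. Its expected failure to be injective is identified in [CCPS24, Remark 1.5] as the obstacle to a classification. We remove this obstacle.

### 1.1. The classification of the stable class

Fix a fibration $\xi\colon B\to BO$ with $B$ connected, and set $\pi=\pi_1(B)$, $\Lambda=\mathbb Z[\pi]$ and $\varepsilon=(-1)^q$. A *normal $(q-1)$-smoothing* is a closed $2q$-manifold $M$ with a $q$-connected lift $\bar\nu\colon M\to B$ of its stable normal bundle. Let $\mathcal S^{\rm st}(M,\bar\nu)$ be the set of $B$-diffeomorphism classes of normal $(q-1)$-smoothings that are bordant to $(M,\bar\nu)$ and have the same Euler characteristic.

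If $(B,\xi)$ is the normal $(q-1)$-type of $M$, then $\mathcal S^{\rm st}(M)$ is the quotient of $\mathcal S^{\rm st}(M,\bar\nu)$ by the fibre homotopy self-equivalences of $B$ that fix the bordism class of $M$. See [Kre99, Theorem C], [CS11, Lemma 2.2] and [Nag24, Section 1.5]. So the set to be computed is $\mathcal S^{\rm st}(M,\bar\nu)$.

Intersections and self-intersections define a quadratic form on $\pi_{q+1}(B,M)$. Its quotient by the radical is the *reduced Wall form* $v=v(M)$. For $q$ even and $\xi$ orientable, this is the intersection form on
$$\ker\big(H_q(M;\Lambda)\to H_q(B;\Lambda)\big)$$
modulo its radical. It may be singular, and its underlying module need not be projective or finitely generated.

We attach two sets to any such form:
$$\hat\ell(v)=\bigsqcup_{[v']}\operatorname{Aut}(v')\backslash\hat\ell(v,v'),\qquad \operatorname{Fill}(\partial v)=\bigsqcup_{[v']}\operatorname{Aut}(v')\backslash\operatorname{Iso}(\partial v,\partial v').$$
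The unions run over isometry classes of forms $v'$. An element of $\hat\ell(v,v')$ is a stable isometry from $v$ to $v'$, taken modulo an analogue of Wall's group $RU(\Lambda)$ (Definition 2.4). An element of $\operatorname{Iso}(\partial v,\partial v')$ is a *boundary isomorphism*. Roughly, this is a map $v\to v'$ that is an isometry modulo operators of finite rank (Definition 4.2). No stabilisation is involved in the second notion.

We write $L_{2q+1}(\Lambda)=U(\Lambda)/RU(\Lambda)$, which is Wall's group $L^s_{2q+1}(\Lambda)$ when $\operatorname{Wh}(\pi)=0$. We write $GW_\varepsilon(\Lambda)$ for the Grothendieck group of nonsingular $\varepsilon$-quadratic forms on finitely generated projective modules.

**Theorem 1.1.** *Let $q\geq3$ and let $(M,\bar\nu)$ be a normal $(q-1)$-smoothing with reduced Wall form $v$. There is a homomorphism $t\colon\Omega_{2q+1}(B,\xi)\to\hat\ell(v,v)$ and, for the resulting action by precomposition, a bijection*
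$$\mathcal S^{\rm st}(M,\bar\nu)\;\cong\;\hat\ell(v)/\Omega_{2q+1}(B,\xi).$$
*Moreover there is an exact sequence*
$$L_{2q+1}(\Lambda)\dashrightarrow\mathcal S^{\rm st}(M,\bar\nu)\xrightarrow{\ \delta\ }\operatorname{Fill}(\partial v)/\Omega_{2q+1}(B,\xi)\xrightarrow{\ \operatorname{ind}\ }GW_\varepsilon(\Lambda).$$
*That is, the fibres of $\delta$ are the orbits of Wall realisation, and the image of $\delta$ is $\operatorname{ind}^{-1}(0)$.*

There is no hypothesis on $\pi$, on orientability, on the parity of $q$ or on the homology of $B$. The only ingredient not determined by $v$ is the homomorphism $t$. In general $t$ is read off from handle decompositions. When $q$ is even, $\xi$ is orientable and $v$ is projective, its action on $\operatorname{Fill}(\partial v)$ is given by a cap product in ordinary homology (Proposition 5.1).

One consequence is that the infinite fundamental groups in the examples of [CCPS24] were necessary.

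**Corollary 1.2.** *Let $M$ be a closed $2q$-manifold with $q\geq3$ and finite fundamental group. Then $\mathcal S_h^{\rm st}(M)$ is finite. If $M$ is orientable, then $\mathcal S^{\rm st}(M)$ is finite.*

### 1.2. Refining the modified surgery obstruction

Let $\mathcal W(M,\bar\nu)$ be the set of $B$-bordisms from $M$ to a normal $(q-1)$-smoothing with the same Euler characteristic. These are taken up to bordism relative to the boundary and $B$-diffeomorphism of the outgoing end. Kreck's obstruction $\Theta$ maps this set to a monoid $\ell_{2q+1}(\Lambda)$, and it recognises the class of the cylinder [Kre99, Theorem 4]. It is not injective, as Example 5.2 confirms.

We replace the monoid by the *$\ell$-groupoid*. Its objects are quadratic forms, and its morphisms of degree zero are the sets $\hat\ell(v,v')$. An isometry $h$ defines a morphism $[h]$.

**Theorem 1.3.** *Let $q\geq3$. Every $B$-bordism $W$ from $M$ to $N$, between normal $(q-1)$-smoothings, determines a morphism $\widehat\Theta(W)\colon v(M)\to v(N)$ in the $\ell$-groupoid, with the following properties.*

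1. *$\widehat\Theta(W)$ depends only on the bordism class of $W$ relative to the boundary, and $\widehat\Theta$ takes unions of bordisms to composites.*
2. *Let $h\colon v(M)\to v(N)$ be an isometry. Then $\widehat\Theta(W)=[h]$ if and only if $W$ is bordant, relative to the boundary, to an $s$-cobordism inducing $h$.*
3. *Every morphism $v(M)\to v'$ equals $[m]\circ\widehat\Theta(W)$ for some bordism $W$ from $M$ to some $N$ and some isometry $m\colon v(N)\to v'$.*

*In particular, $\widehat\Theta\colon\mathcal W(M,\bar\nu)\to\hat\ell(v(M))$ is a bijection.*

Part (3) uses the same construction as Wall realisation and [CCPS24, Theorem 1.3]. Part (2) strengthens Kreck's theorem by prescribing the induced isometry. For simply-connected $4k$-manifolds, Nagy [Nag26] has defined a different obstruction that also records this isometry. The composition law in (1) is what turns a criterion for being an $s$-cobordism into a classification of all bordisms. It also follows that an automorphism $h$ of $v(M)$ is induced by a $B$-diffeomorphism exactly when $[h]$ lies in the image of $t$.

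To pass from Theorem 1.3 to Theorem 1.1, we prove an algebraic exact sequence for arbitrary modules (Theorem 4.6). It is modelled on the sequence of Crowley and Sixt [CS11, Theorem 5.11] for free modules. Its proof follows the idea of [CCPS24, Chapter 6] of viewing boundary isomorphisms as primitive embeddings.

### 1.3. Extended symmetric forms

Suppose that $q$ is even and $\xi$ is orientable. Put $Q=H_q(B;\Lambda)$, and let $\bar H(M)$ be the quotient of $H_q(M;\Lambda)$ by the radical of the intersection form $\lambda$. The *extended symmetric form* of $(M,\bar\nu)$ is
$$\bar\lambda(M,\bar\nu)=\big(\bar H(M),\ \lambda,\ \bar\nu_*\colon\bar H(M)\to Q\big).$$
Lemma 6.1 shows that $\bar\nu_*$ descends to $\bar H(M)$ under the hypothesis below. Isometries are required to commute with the maps to $Q$. Let $\mathcal S^{\rm st}(\bar\lambda)$ be the set of isometry classes of extended forms that become isometric to $\bar\lambda$ when the same standard hyperbolic form, mapping to zero in $Q$, is added to both.

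Crowley's Q-form conjecture [B+21, Problem 11] concerns the extent to which this invariant classifies bordant smoothings.

**Theorem 1.4.** *Let $q\geq4$ be even and let $\xi$ be orientable. Suppose that $H_q(B;\Lambda)$ and the image of the cellular differential $C_q(B;\Lambda)\to C_{q-1}(B;\Lambda)$ are projective. Then for every normal $(q-1)$-smoothing $(M,\bar\nu)$, the map*
$$\bar\lambda\colon\mathcal S^{\rm st}(M,\bar\nu)/L_{2q+1}(\Lambda)\longrightarrow\mathcal S^{\rm st}(\bar\lambda(M,\bar\nu))$$
*is a bijection.*

By Schanuel's lemma the hypothesis is independent of the cell structure. For $\pi=1$ it says that $H_q(B)$ is free, and we recover Nagy's classification [Nag24].

Now let $M_{a,b}=N_{a,b}\#(S^1\times S^{4k-1})$ be the manifolds of [CCPS24, Section 9.2]. Here $k\geq2$, and $a,b$ are coprime positive integers with $(2k)!$ dividing $ab$. They include the manifolds $M_i$ that are shown there to have infinite homotopy stable class. As in that paper, a subscript $+$ means that manifolds carry an orientation and an identification of the fundamental group with $\mathbb Z$. All maps, including stable diffeomorphisms, respect these data.

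With $\Lambda=\mathbb Z[x^{\pm1}]$, define the abelian group
$$U_m=\{\,u\in\Lambda/2m\Lambda\ :\ \bar uu=1+2m(s+\bar s)\text{ for some }s\in\Lambda\,\}.$$
The condition is independent of the lift of $u$ to $\Lambda$.

**Theorem 1.5.** *For $M=M_{a,b}$ there are bijections*
$$\mathcal S_+^{\rm st}(M)/L_{4k+1}(\Lambda)\;\cong\;\mathcal S^{\rm st}_{h,+}(M)\;\cong\;\mathcal S^{\rm st}(\bar\lambda(M,\bar\nu))\;\cong\;U_{ab}/\{\pm x^i\}.$$

The injectivity of the map from the first set to the third was conjectured in [CCPS24, Section 1.4].

Theorems 1.1, 1.3 and 1.4 also hold for $q=2$ in the topological category when $\pi$ is good; see Remark 3.9.

### Organisation

Section 2 introduces the $\ell$-groupoid. Section 3 constructs $\widehat\Theta$ and proves Theorem 1.3. Section 4 treats boundary isomorphisms. Section 5 proves Theorem 1.1 and Corollary 1.2. Section 6 proves Theorems 1.4 and 1.5.

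### Conventions

The space $B$ has the homotopy type of a CW-complex. Modules are right $\Lambda$-modules. The involution is $\bar g=w(g)g^{-1}$, where $w=w_1(\xi)$, and it is used to form duals and tensor products. Homology has coefficients in $\Lambda$ unless others are shown. All manifolds and bordisms carry $B$-structures, and "bordant" always means relative to the boundary.

## 2. Quadratic modules and the ℓ-groupoid

In this section we extend Wall's definition of the odd-dimensional $L$-groups [Wal99, Chapter 6] by allowing an arbitrary quadratic module as an extra summand. The techniques with transvections are classical. Quadratic modules of this generality were used in manifold topology in [GRW18].

### 2.1. Quadratic modules

Let $Q_\varepsilon(\Lambda)=\Lambda/\{c-\varepsilon\bar c\}$. A *quadratic module* is a module $V$ with a biadditive map $\lambda\colon V\times V\to\Lambda$ and a function $\mu\colon V\to Q_\varepsilon(\Lambda)$ such that
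$$\lambda(xc,yd)=\bar c\lambda(x,y)d,\qquad \lambda(y,x)=\varepsilon\overline{\lambda(x,y)},\qquad \lambda(x,x)=\mu(x)+\varepsilon\overline{\mu(x)},$$
$$\mu(xc)=\bar c\mu(x)c,\qquad \mu(x+y)=\mu(x)+\mu(y)+[\lambda(x,y)].$$
Its *radical* is the submodule of those $x$ with $\lambda(x,V)=0$ and $\mu(x)=0$. If $\varepsilon=1$ and $w$ is trivial, then $[c]\mapsto c+\bar c$ is injective, so $\lambda$ determines $\mu$.

A *hyperbolic pair* is a pair $(e,f)$ with $\mu(e)=\mu(f)=0$ and $\lambda(e,f)=1$. It spans an orthogonal summand, the hyperbolic plane $\mathbb H$. We put $V_g=V\oplus\mathbb H^g$, with *standard pairs* $(e_i,f_i)$.

Given a hyperbolic pair $(e,f)$, a vector $y\in\langle e,f\rangle^\perp$ and $c\in\Lambda$ with $[c]=\mu(y)$, the *transvection* $\tau(e,y,c)$ is the isometry
$$e\mapsto e,\qquad f\mapsto f+y-\varepsilon ec,\qquad z\mapsto z-\varepsilon e\lambda(y,z)\quad\text{for }z\in\langle e,f\rangle^\perp.\tag{2.1}$$
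Every $f'$ for which $(e,f')$ is hyperbolic has the form $f+y-\varepsilon ec$. It follows that the transvections at $(e,f)$ are exactly the isometries that fix $e$ and induce the identity on $e^\perp/e\Lambda$. They form a group, on which the vector $y$ is additive.

**Definition 2.2.** An isometry $\rho$ is *basic at $(e,f)$* if one of the following holds.

- (a) $\rho(e)=e\gamma$ for some $\gamma\in\pm\pi$, and $\rho$ induces the identity on $e^\perp/e\Lambda$.
- (b) $\rho$ is the *flip*, which sends $(e,f)$ to $(f,\varepsilon e)$ and fixes $\langle e,f\rangle^\perp$.

Let $RU(V)\subseteq\bigcup_g\operatorname{Aut}(V_g)$ be the subgroup generated by the isometries that are basic at a standard pair.

An isometry of type (a) is the product of a transvection and the rescaling $(e,f)\mapsto(e\gamma,f\bar\gamma^{-1})$.

**Lemma 2.3.** *The group $RU(V)$ contains*

1. *every isometry of $V_g$ that is basic at some hyperbolic pair;*
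2. *every isometry of $V_g$ that restricts to a simple automorphism of $F=\langle e_1,\dots,e_g\rangle$ and induces the identity on $F^\perp/F=V$.*

*Proof.* (1) Let $\rho$ be basic at $(e,f)$, and put $(e',f')=(e_{g+1},f_{g+1})$. The transvection $\tau(e',-f,0)$ sends $e$ to $e+e'$. The transvection at the pair $(f',\varepsilon e')$ with vector $-\varepsilon e$ and $c=0$ sends $e+e'$ to $e'$. It lies in $RU(V)$, being conjugate by a flip to a transvection at $(e',f')$. After one more transvection at $(e',f')$ we have $\omega\in RU(V)$ with $\omega(e,f)=(e',f')$. Then $\omega(\rho\oplus1)\omega^{-1}$ is basic at a standard pair.

(2) For $i\neq j$, the transvection $\tau(e_i,f_jd,0)$ fixes $V$ and acts on $F$ by the elementary operation $e_j\mapsto e_j-e_i\bar d$. After stabilising and composing with these and with rescalings, we may assume that our isometry $\rho$ fixes each $e_i$. It induces an isometry $\rho'$ of $e_g^\perp/e_g\Lambda=V_{g-1}$ of the same kind, and $\rho(\rho'\oplus1)^{-1}$ is basic at $(e_g,f_g)$. Now use induction on $g$. ∎

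### 2.2. The ℓ-groupoid

**Definition 2.4.** The objects of the *$\ell$-groupoid* are quadratic modules. A morphism $V\to V'$ is a class of isometries $\varphi\colon V_g\to V'_{g'}$, modulo stabilisation $\varphi\sim\varphi\oplus1_{\mathbb H}$ and left multiplication by $RU(V')$. Its *degree* is $g-g'$. The set of morphisms of degree zero is $\hat\ell(V,V')$.

To compose two morphisms, stabilise their representatives until they are composable. This is well defined by Lemma 2.3(1), since a conjugate of a basic isometry is basic.

The group $RU(0)$ is Wall's $RU(\Lambda)$. Indeed, Wall's generators are a flip and the isometries of Lemma 2.3(2). Conversely, a transvection at $(e_i,f_i)$ is a product of transvections with vectors $e_jd$ and $f_jd$ or $0$, and these are among Wall's generators. Thus $L_{2q+1}(\Lambda)=\hat\ell(0,0)$, and $L^s_{2q+1}(\Lambda)$ is the kernel of the torsion homomorphism from this group to $\operatorname{Wh}(\pi)$.

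An element $\alpha\in L_{2q+1}(\Lambda)$ gives $\alpha_V=[1_V\oplus\alpha]\in\hat\ell(V,V)$. For every morphism $x\colon V\to V'$ we have
$$x\circ\alpha_V=\alpha_{V'}\circ x.\tag{2.5}$$
To see this, note that permutations of the standard planes lie in $RU$. So we may let $\alpha$ act on planes that a representative of $x$ does not use.

## 3. The refined modified surgery obstruction

In this section we prove Theorem 1.3. We assume $q\geq3$ and abbreviate "normal $(q-1)$-smoothing" to "smoothing". A bordism from $M$ to $N$ is written $W\colon M\to N$, its reverse is $W^{-1}$, and unions are written as composites. Since $W^{-1}W$ is bordant to a cylinder, smoothings and bordism classes of bordisms form a groupoid. If a smoothing exists, then $B$ has finite $q$-skeleton up to homotopy. We need no further finiteness condition.

### 3.1. Wall forms and traces

For a $q$-connected map $X\to B$, put $K(X)=H_{q+1}(B,X)\cong\pi_{q+1}(B,X)$. We use two standard facts; see [Wal99, Chapter 1 and Theorem 5.2] and [Kre99, Section 5].

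**(S1)** Let $M$ be a smoothing. An element of $K(M)$ determines a regular homotopy class of immersions $S^q\times D^q\to M$. Intersections and self-intersections make $K(M)$ a quadratic module, and $\lambda$ is pulled back from the intersection form on $H_q(M)$. A finite family on which $\lambda$ and $\mu$ vanish is represented by disjoint embeddings. The $B$-structure extends over handles attached along them, so that the cores represent the given classes.

**(S2)** Let $W\colon M\to N$ be a bordism. Classes in $K(M)$ and $K(N)$ with the same images in $\pi_{q+1}(B,W)$ have the same values of $\lambda$ and $\mu$. Indeed, they are joined by framed immersed cylinders in $W$, whose double arcs pair off the double points.

The reduced Wall form $v(M)$ is the quotient of $K(M)$ by its radical. By (S2), an $s$-cobordism $W\colon M\to N$ induces an isometry $K(M)\cong K(W)\cong K(N)$, and hence an isometry $h_W\colon v(M)\to v(N)$.

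**Lemma 3.1.** *Let $\Sigma$ be a smoothing, and let $T\colon\Sigma\to N$ be a bordism with $N$ and $T$ connected and $\pi_1(N)\cong\pi_1(T)\cong\pi$. Suppose that $C_*(T,\Sigma)$ is simple homotopy equivalent to a based free module $F$ in degree $q+1$. Then $N$ is a smoothing if and only if the map $K(\Sigma)\to F^*$ given by $\lambda$ is onto.*

*In that case the basis of $F$ maps to the vectors $e_i$ of a family of orthogonal hyperbolic pairs $(e_i,f_i)$ in $K(\Sigma)$, and the inclusions into $T$ induce an isometry $F^\perp/F\cong K(N)$.*

*Proof.* By duality, $H_*(T,N)$ is $F^*$, concentrated in degree $q$. The triples $(B,T,\Sigma)$ and $(B,T,N)$ give exact sequences
$$F\to K(\Sigma)\to K(T)\to0,$$
$$0\to H_{q+1}(B,N)\to K(T)\to F^*\to H_q(B,N)\to0,$$
and show that $H_i(B,N)=0$ for $i<q$. Up to sign, the composite $K(\Sigma)\to F^*$ is given by $\lambda$. This proves the criterion and identifies $K(N)$ with $F^\perp/F$.

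By (S2), this identification is an isometry, and $\lambda$ and $\mu$ vanish on $F$. Choose $f_j$ with $\lambda(e_i,f_j)=\delta_{ij}$. Adding suitable elements of $F$ to the $f_j$ makes $\lambda$ and $\mu$ vanish on their span. ∎

**Definition 3.2.** A bordism $T\colon\Sigma\to N$ between smoothings as in Lemma 3.1 is a *trace*. It is *geometric* if it is obtained from $\Sigma\times I$ by attaching $(q+1)$-handles.

An isometry $\beta\colon v(\Sigma)\to v(N)_g$ is *adapted* to $T$ if it maps $F$ onto $\langle e_1,\dots,e_g\rangle$ by a simple isomorphism and induces the identification of Lemma 3.1 on $F^\perp/F$. We set $\widehat\Theta(T)=[\beta]$.

Adapted isometries exist by Lemma 3.1, and $[\beta]$ is independent of the choice by Lemma 2.3(2). The simplest example is the *standard trace* $M\#W_g\to M$, with its adapted isometry $v(M\#W_g)=v(M)_g$.

**Lemma 3.3.** *Let $T_1\colon\Sigma\to P$ and $T_2\colon P\to N$ be traces, with adapted isometries $\beta_1$ and $\beta_2$. Then $T_2T_1$ is a trace, and $(\beta_2\oplus1)\beta_1$ is adapted to it. Hence $\widehat\Theta(T_2T_1)=\widehat\Theta(T_2)\widehat\Theta(T_1)$.*

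*Proof.* The triple $(T_2T_1,T_1,\Sigma)$ gives a based exact sequence $0\to F_1\to F\to F_2\to0$. In $K(\Sigma)$, the submodule $F$ is the preimage of $F_2\subseteq K(P)=F_1^\perp/F_1$. All the identifications of Lemma 3.1 are induced by inclusions into $T_2T_1$, so they are compatible. ∎

**Lemma 3.4.** *Let $T_\pm\colon\Sigma\to N_\pm$ be traces. Then $W=T_+T_-^{-1}$ is an $s$-cobordism if and only if $\lambda$ induces a simple isomorphism $F_+\to F_-^*$. In that case $h_W$ is the composite*
$$v(N_-)\cong(F_-\oplus F_+)^\perp\cong v(N_+),$$
*where the complement is taken in $v(\Sigma)$, and $\widehat\Theta(T_+)\widehat\Theta(T_-)^{-1}=[h_W]$.*

*Proof.* Poincaré duality is a simple equivalence. So the triple $(W,T_-,N_-)$ shows that $C_*(W,N_-)$ is simple homotopy equivalent to the complex $F_+\to F_-^*$ given by $\pm\lambda$. This proves the first statement.

Suppose that the condition holds. Then $F_-\oplus F_+$ is a hyperbolic summand. A class of $K(\Sigma)$ orthogonal to it has the same image in $K(W)$ as the corresponding classes of $K(N_\pm)$. This gives the formula for $h_W$. Using dual bases of $F_-$ and $F_+$, we obtain adapted isometries $\beta_\pm$ such that $\beta_+\beta_-^{-1}$ is $h_W\oplus1$ followed by flips. ∎

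### 3.2. Bordism invariance

A *presentation* of a bordism $W\colon M\to N$ between smoothings is a decomposition $W=T_+T_-^{-1}$, where $T_-\colon\Sigma\to M$ and $T_+\colon\Sigma\to N$ are geometric traces. Its *value* is $\widehat\Theta(T_+)\widehat\Theta(T_-)^{-1}$.

Every bordism class contains a bordism with a presentation. First make $W\to B$ $q$-connected by surgery below the middle dimension. Both $(W,M)$ and $(W,N)$ are then $(q-1)$-connected, so handle trading [Wal71] leaves only handles of index $q$ and $q+1$. The level $\Sigma$ between these is a smoothing, because $\Sigma\to W$ is $q$-connected.

**Proposition 3.5.** *If $W$ is bordant to an $s$-cobordism $W'$, then every presentation of $W$ has value $[h_{W'}]$.*

*Proof.* We first show that $W'$ is obtained from $W$ by surgeries on disjoint $q$-spheres. Both $W\to B$ and $W'\to B$ are $q$-connected. Let $Z^{2q+2}$ be a bordism between them, and make $Z\to B$ $q$-connected. Then $(Z,W)$ is $(q-1)$-connected, so $\pi_q(Z,W)$ is finitely generated. It is also a quotient of $\pi_{q+1}(B,Z)$. Hence finitely many surgeries on $q$-spheres in $Z$ kill it. We kill $\pi_q(Z,W')$ in the same way.

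Handle trading now builds $Z$ from $W$ using handles of index $q$ and $q+1$ only, with surjective handle differential. Connected sums with $S^{q+1}\times S^{q+1}$ supply extra $(q+1)$-handles with zero differential. Slide these over the old $(q+1)$-handles until their differentials give the basis of $q$-handles. By the Whitney trick they then cancel the $q$-handles. Only $(q+1)$-handles remain, as required.

Let $W=T_+T_-^{-1}$ be a presentation with middle level $\Sigma$. The surgery spheres and the cocores of the handles of $T_\pm$ have dimension $q$, whereas $W$ has dimension $2q+1$. So we can isotope the spheres into a collar $\Sigma\times I$ of the middle level.

Let $U\subset\Sigma\times I$ be the boundary connected sum of a collar of $\Sigma\times0$ with tubular neighbourhoods of the spheres. Its inner boundary $\Sigma'\cong\Sigma\#W_r$ is a smoothing, and $U\colon\Sigma'\to\Sigma$ is a geometric trace. The surgeries replace each summand $S^q\times D^{q+1}$ of $U$ by $D^{q+1}\times S^q$. They produce another geometric trace $U'\colon\Sigma'\to\Sigma$.

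Let $Y\colon\Sigma'\to\Sigma\times1$ be the closure of the complement of $U$. It has fundamental group $\pi$ by general position. By excision there are simple equivalences
$$C_*(Y,\Sigma')\simeq C_*(\Sigma\times I,U)\simeq C_{*-1}(U,\Sigma\times0).$$
So $Y$ is a trace. Since $YU^{-1}$ is the cylinder, Lemma 3.4 gives $\widehat\Theta(Y)=\widehat\Theta(U)$.

The bordism $U'U^{-1}$ is a connected sum of a cylinder with $(2q+1)$-spheres, so it is also an $s$-cobordism. It contains a cylinder on $\Sigma^\circ$, the complement in $\Sigma$ of some discs. Since $K(\Sigma^\circ)\to K(\Sigma)$ is onto, it induces the identity. Thus $\widehat\Theta(U')=\widehat\Theta(U)=\widehat\Theta(Y)$.

Finally, $W'=(T_+Y)(T_-U')^{-1}$. By Lemmas 3.3 and 3.4,
$$[h_{W'}]=\widehat\Theta(T_+)\widehat\Theta(Y)\widehat\Theta(U')^{-1}\widehat\Theta(T_-)^{-1}=\widehat\Theta(T_+)\widehat\Theta(T_-)^{-1}.\qquad∎$$

**Lemma 3.6.** *If $W\colon M\to P$ and $W'\colon P\to N$ have presentations with values $x$ and $x'$, then $W'W$ is bordant to a bordism with a presentation of value $x'x$.*

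*Proof.* Write $W=T_+T_-^{-1}$ and $W'=T'_+(T'_-)^{-1}$. Seen from $P$, both $T_+$ and $T'_-$ consist of $q$-handles, and their attaching spheres can be made disjoint. Attach both families to $P\times I$, and call the result $Z$. The map $Z\to B$ is $q$-connected, so the other end of $Z$ is a smoothing.

We have $Z=T_+S=T'_-S'$ for geometric traces $S$ and $S'$. Hence $W'W$ is bordant to $(T'_+S')(T_-S)^{-1}$. Lemma 3.3 gives $\widehat\Theta(T_+)\widehat\Theta(S)=\widehat\Theta(T'_-)\widehat\Theta(S')$, so this presentation has value $x'x$. ∎

*Proof of Theorem 1.3(1).* Define $\widehat\Theta(W)$ to be the value of a presentation of a bordism in the class of $W$. Suppose that $W'$ and $W''$ are in this class and have presentations with values $x'$ and $x''$. The reverse of a presentation has the inverse value, and $(W'')^{-1}W'$ is bordant to a cylinder. So Lemma 3.6 and Proposition 3.5 give $(x'')^{-1}x'=1$. Thus $\widehat\Theta$ is well defined, and it respects composition by Lemma 3.6. ∎

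This agrees with Definition 3.2 on geometric traces. Counting handles shows that $\chi(N)-\chi(M)=2\varepsilon\deg\widehat\Theta(W)$.

### 3.3. Existence and uniqueness of realisations

**Construction 3.7.** Let $\Sigma$ be a smoothing and let $\beta\colon v(\Sigma)\to V_g$ be an isometry. A *realisation* of $\beta$ is a pair $(T,m)$, where $T\colon\Sigma\to N$ is a geometric trace, $m\colon v(N)\to V$ is an isometry, and $(m^{-1}\oplus1)\beta$ is adapted to $T$.

To construct one, lift the classes $\beta^{-1}(e_i)$ to $K(\Sigma)$ and attach handles along them by (S1). The classes $\beta^{-1}(f_i)$ verify the criterion of Lemma 3.1.

Realisations can be built in two stages. Suppose that $(T_1,m_1)$ realises $\beta$ regarded as an isometry to $(V_{g-r})_r$, and that $(T_2,m_2)$ realises $m_1$. Then $(T_2T_1,m_2)$ realises $\beta$, by Lemma 3.3.

Call $(T,m)$ and $(T',m')$ *equivalent* if $T'T^{-1}$ is bordant to an $s$-cobordism inducing $(m')^{-1}m$. This is an equivalence relation, and it is preserved by precomposing both traces with a third.

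**Proposition 3.8.** *Let $\rho$ be a product of isometries of $V_g$ that are basic at standard pairs. Then every realisation of $\beta$ is equivalent to every realisation of $\rho\beta$.*

*Proof.* If $\rho$ is the product of all $g$ flips, this is Lemma 3.4. It follows that any two realisations of one isometry are equivalent. So for each basic $\rho$ it suffices to find one equivalent pair of realisations. We may renumber the planes.

Suppose that $\rho$ is of type (a) at $(e_g,f_g)$. Use two stages with $r=1$. The first stage $(T_1,m_1)$ for $\beta$ is also a first stage for $\rho\beta$. Hence $(T_2T_1,m_2)$ realises both.

Suppose that $\rho$ is the flip $\sigma$ at $(e_1,f_1)$. Use two stages with $r=g-1$. If $(T_1,m_1)$ is a first stage for $\beta$, then $(T_1,\sigma m_1)$ is one for $\sigma\beta$. Realisations of $m_1$ and $\sigma m_1$ are equivalent by Lemma 3.4. ∎

*Proof of Theorem 1.3(2) and (3).* One direction of (2) is Proposition 3.5. For the other, let $W=T_+T_-^{-1}$ be a presentation with adapted isometries $\beta_\pm$, and suppose that $\widehat\Theta(W)=[h]$. Precomposing $T_\pm$ with a standard trace stabilises $\beta_\pm$ and preserves the bordism class of $W$. We may therefore assume that
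$$\beta_+=\rho\,(h\oplus1)\beta_-$$
with $\rho$ as in Proposition 3.8. Now $(T_-,h)$ realises $(h\oplus1)\beta_-$, and $(T_+,1)$ realises $\beta_+$. These realisations are equivalent, which is the assertion.

For (3), represent the morphism by an isometry $\beta$ defined on $v(M)_g=v(M\#W_g)$. Let $(T,m)$ realise $\beta$, let $T_0$ be the standard trace, and take $W=TT_0^{-1}$.

The map $\mathcal W(M,\bar\nu)\to\hat\ell(v(M))$ is well defined by (1) and (2), and onto by (3). If $W$ and $W'$ have the same image, then $\widehat\Theta(W'W^{-1})=[h]$ for some isometry $h$. By (2) and the $s$-cobordism theorem, $W'W^{-1}$ is bordant to the mapping cylinder of a $B$-diffeomorphism. So $W$ and $W'$ agree in $\mathcal W(M,\bar\nu)$. ∎

**Remark 3.9.** Let $q=2$, work in the topological category, and suppose that $\pi$ is good. The embedding statement in (S1) was used only for classes $e_i$ that belong to orthogonal hyperbolic pairs. The $f_i$ are then framed algebraic duals. So the sphere embedding theorem [FQ90, PRT20] gives disjoint embeddings with geometric duals, and surgery on them preserves $\pi$. Handle decompositions, general position and the $s$-cobordism theorem are available in dimensions five and six [FQ90]. With these substitutions, the proofs in this section and their consequences below apply unchanged.

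## 4. Boundary isomorphisms and primitive embeddings

This section is algebraic. We compute $\hat\ell(V,V')$ modulo $L_{2q+1}(\Lambda)$ in terms of maps between $V$ and $V'$ themselves.

### 4.1. Boundary isomorphisms

For $x\in V$ and $y\in V'$, let $yx^*\colon V\to V'$ be the map $z\mapsto y\lambda(x,z)$. It is adjoint to $\varepsilon xy^*$. A finite sum of such maps is said to have *finite rank*. By the dual basis lemma, the identity of a quadratic module has finite rank if and only if the module is finitely generated, projective and nonsingular.

Let $D(V)$ be the abelian group generated by biadditive symbols $\{x,x'\}$, for $x,x'\in V$, subject to
$$\{xd,x'\}=\{x,x'\bar d\},\qquad \{x,x'\}=\varepsilon\{x',x\}.$$
An element $s=\sum\{x_i,x_i'\}$ determines an endomorphism and a quadratic function:
$$\operatorname{sym}(s)=\sum\big(x_i(x_i')^*+\varepsilon x_i'x_i^*\big),\qquad s(z)=\sum[\lambda(z,x_i)\lambda(x_i',z)]\in Q_\varepsilon(\Lambda).$$

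**Lemma 4.1.** *Suppose that $\varepsilon=1$, $w$ is trivial, and $V$ is projective with a hermitian form whose adjoint $V\to V^*$ is injective. Then $\operatorname{sym}\colon D(V)\to\operatorname{End}(V)$ is injective.*

*Proof.* Consider the map $D(V)\to V\otimes_\Lambda V$ given by $\{x,x'\}\mapsto x\otimes x'+x'\otimes x$. It is injective for free modules, because $Q_+(\Lambda)\to\Lambda$ is injective. So it is injective for projective modules. The maps $V\otimes_\Lambda V\to V\otimes_\Lambda V^*\to\operatorname{End}(V)$ are also injective, since $V$ is projective. ∎

**Definition 4.2.** A *boundary isomorphism* from $V$ to $V'$ is a triple $(a,b,s)$, with homomorphisms $a\colon V\to V'$ and $b\colon V'\to V$ and an element $s\in D(V)$, such that $1-ab$ has finite rank and
$$\lambda(az,z')=\lambda(z,bz'),\qquad ba+\operatorname{sym}(s)=1,\qquad \mu(az)+s(z)=\mu(z).$$
*Homotopy* is the equivalence relation generated by the moves
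$$(a,b,s)\longmapsto\big(a+yx^*,\ \ b+\varepsilon xy^*,\ \ s-\{by+\varepsilon xc,\,x\}\big),\tag{4.3}$$
where $x\in V$, $y\in V'$ and $[c]=\mu(y)$. The set of homotopy classes is $\operatorname{Iso}(\partial V,\partial V')$.

These triples are modelled on the components of an isomorphism of boundary formations in [CS11, Lemma 4.3]. An isometry $h$ gives the triple $(h,h^{-1},0)$. The proof of Proposition 4.5 shows that a move takes boundary isomorphisms to boundary isomorphisms. For the second equation this can be seen directly, since $\lambda(y,y)=c+\varepsilon\bar c$ gives
$$(b+\varepsilon xy^*)(a+yx^*)=ba+\operatorname{sym}\{by+\varepsilon xc,\,x\}.\tag{4.4}$$

### 4.2. Primitive embeddings

A *primitive embedding* is an isometric injection $j\colon V\to V'_r$ together with an orthogonal decomposition $V'_r=j(V)\oplus E$, where $E$ is finitely generated, projective and nonsingular. Let $p\colon V'_r\to V$ be the projection, which is adjoint to $j$. Two primitive embeddings are *equivalent* if they are related by stabilisations and by replacements of $(j,p)$ with $(\rho^{-1}j,p\rho)$, for $\rho\in RU(V')$.

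To a primitive embedding we associate the triple
$$a=\operatorname{pr}_{V'}\circ\, j,\qquad b=p|_{V'},\qquad s=\sum_{i=1}^r\{pf_i,pe_i\}.$$

**Proposition 4.5.** *This construction is a bijection from equivalence classes of primitive embeddings to $\operatorname{Iso}(\partial V,\partial V')$.*

*Proof.* Put $(x_i,x_i')=(pf_i,pe_i)$. A pair of adjoint maps $(j,p)$ is the same as a pair of adjoint maps $(a,b)$ together with this list of pairs, because adjointness forces
$$jz=az+\sum_i\big(\varepsilon e_i\lambda(x_i,z)+f_i\lambda(x_i',z)\big).$$
It follows that $pj=ba+\operatorname{sym}(s)$ and $\mu(jz)=\mu(az)+s(z)$.

Suppose that $pj=1$. Then $1-jp$ is the orthogonal projection onto $E=\ker p$. Its blocks with source or target $\mathbb H^r$ have finite rank, and its remaining block is $1-ab$. So $1_E$ has finite rank exactly when $1-ab$ does. Thus a primitive embedding is the same as a boundary isomorphism together with an expression $s=\sum\{x_i,x_i'\}$.

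*The equivalence class does not depend on the expression.* The following operations on the list are equivalences, and they fix $a$ and $b$.

- (i) Permute the pairs.
- (ii) Replace $(x,x')$ by $(\varepsilon x',x)$. This is a flip.
- (iii) Replace $(x,x'),(z,z')$ by $(x+zd,x'),(z,z'-x'\bar d)$. This is the isometry $f_1\mapsto f_1+f_2d$, $e_2\mapsto e_2-e_1\bar d$.
- (iv) Insert a pair $(0,x')$. For this, stabilise by a plane $(e,f)$ and apply a transvection at $(f,\varepsilon e)$ with vector $\varepsilon j(x')$.

Consider the commutative monoid of lists modulo these operations. In it $(x,0)=0$, by (ii) and (iv). Operation (iii) with $d=1$ and $z'=x'$ gives additivity in the first variable. Then (ii) gives additivity in the second variable and the symmetry relation. Operation (iii) with $x=z'=0$ gives $(zd,x')=(z,x'\bar d)$. So this monoid is $D(V)$, as required.

*Moves are equivalences.* Let $y\in V'$ and take $\rho=\tau(e_i,y,c)$. By (2.1), passing to $(\rho^{-1}j,p\rho)$ has the effect
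$$a\mapsto a-y(x_i')^*,\qquad b\mapsto b-\varepsilon x_i'y^*,\qquad x_i\mapsto x_i+by-\varepsilon x_i'c,$$
and leaves the other entries of the list unchanged. This is the move (4.3) with $x=-x_i'$. By (iv), every move arises in this way.

*Equivalences are homotopies.* The element $\sum\{f_i,e_i\}\in D(\mathbb H^r)$ corresponds to the hyperbolic form under the identification of $D(\mathbb H^r)$ with the group of quadratic forms on $\mathbb H^r$. So isometries of $\mathbb H^r$ do not change the triple. Every generator of $RU(V')$ is a product of such isometries and a transvection whose vector lies in $V'$. We have just seen that the latter is a move. ∎

Define the *index* of a boundary isomorphism by
$$\operatorname{ind}=[E]-[\mathbb H^r]\in GW_\varepsilon(\Lambda).$$
It is a homotopy invariant by Proposition 4.5.

Primitive embeddings compose by $(j'\oplus1)j$. This respects equivalence by Lemma 2.3, since a basic isometry of an orthogonal summand extends by the identity to a basic isometry. On triples the composition is
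$$(a',b',s')\circ(a,b,s)=(a'a,\ bb',\ s+b_*s'),$$
and the index is additive.

An isometry $\varphi\colon V_g\to V'_g$ restricts to a primitive embedding of $V$ with complement $\varphi(\mathbb H^g)$. This defines a map $\delta$, which respects composition.

**Theorem 4.6.** *For all quadratic modules $V$ and $V'$ there is an exact sequence*
$$L_{2q+1}(\Lambda)\dashrightarrow\hat\ell(V,V')\xrightarrow{\ \delta\ }\operatorname{Iso}(\partial V,\partial V')\xrightarrow{\ \operatorname{ind}\ }GW_\varepsilon(\Lambda).$$

*Proof.* By Proposition 4.5, $\delta[\varphi]=\delta[\varphi']$ if and only if, after stabilisation, there is $\rho\in RU(V')$ such that $\rho\varphi$ and $\varphi'$ agree on $V$ and take $\mathbb H^g$ to the same submodule. This says that $\varphi'=\rho\varphi(1\oplus\alpha)$ for an isometry $\alpha$ of $\mathbb H^g$.

Clearly $\operatorname{ind}\circ\,\delta=0$. Conversely, every nonsingular form on a finitely generated projective module is an orthogonal summand of some $\mathbb H^n$. So if the index vanishes, then $E\oplus\mathbb H^n\cong\mathbb H^{r+n}$ for some $n$. The embedding then extends to an isometry $V_{r+n}\to V'_{r+n}$. ∎

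## 5. The stable class

In this section we combine Sections 3 and 4. We then describe the action of the bordism group and give two consequences.

### 5.1. Proof of Theorem 1.1

For a closed $(2q+1)$-dimensional $B$-manifold $X$, define
$$t(X)=\widehat\Theta\big((M\times I)\sqcup X\big)\in\hat\ell(v,v).$$
By Theorem 1.3(1), $t$ is a homomorphism, and $\widehat\Theta(W\sqcup X)=\widehat\Theta(W)\circ t(X)$.

Up to bordism, two bordisms with the same ends differ by a closed manifold. So passing to the outgoing end identifies $\mathcal W(M,\bar\nu)/\Omega_{2q+1}(B,\xi)$ with $\mathcal S^{\rm st}(M,\bar\nu)$. Theorem 1.3 now gives the required bijection.

By (2.5), the action of $L_{2q+1}(\Lambda)$ commutes with isometries and with the action of the bordism group. By Construction 3.7, $\alpha$ sends a smoothing $N$ to the smoothing $\alpha N$ obtained from $N\#W_g$ by surgery on the classes $\alpha^{-1}(e_i)\in\mathbb H^g$. This is Wall realisation [Wal99, Theorem 6.5]. These classes span a lagrangian in the surgery kernel of $N\#W_g\to N$, so $\alpha N$ is homotopy equivalent to $N$ over $B$.

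The index vanishes on isometries and on $\delta t(X)$. The exact sequence therefore follows from Theorem 4.6, by taking the union over $v'$ and passing to orbits. ∎

### 5.2. The action of the bordism group

The projection $K(M)\to v$ is an element of $\operatorname{Hom}(K(M),v)=H^{q+1}(B,M;v)$. Let $\kappa\in H^{q+1}(B;v)$ be its image. Write $[X]_B\in H_{2q+1}(B;\mathbb Z^w)$ for the image of the fundamental class of $X$, and write $\partial\colon K(M)\to H_q(M)$ for the connecting map. The sign below depends only on $q$ and on conventions.

**Proposition 5.1.** *Choose $u\in H^q(M;v)$ with*
$$\bar\nu_*(u\cap[M])=\pm\,\kappa\cap[X]_B\in H_q(B;v).$$
*Then $\delta t(X)$ has a representative $(a,b,s)$ with $a[z]=[z]+\langle u,\partial z\rangle$ for all $z\in K(M)$.*

*If $q$ is even, $\xi$ is orientable and $v$ is projective, then $a$ determines $b$ and $s$. In that case $\delta t(X)$ depends only on $\kappa\cap[X]_B$.*

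*Proof.* The sequence
$$K(M)\otimes_\Lambda v\to H_q(M;v)\to H_q(B;v)\to0$$
is exact. So $u$ exists, and a different choice changes $\langle u,\partial(-)\rangle$ by a map of finite rank. Such a change is achieved by moves, so it suffices to find one $u$ that works.

Represent $t(X)$ by an isometry $\varphi$ of $v_g=v(\Sigma)$, where $\Sigma=M\#W_g$. Conjugating by the standard trace shows that $(\Sigma\times I)\sqcup X$ has obstruction $[\varphi]$. By Theorem 1.3(2), it is bordant to the mapping cylinder of a $B$-diffeomorphism $d$ of $\Sigma$ inducing $\varphi$. The mapping torus $X'$ of $d$ satisfies $[X']_B=[X]_B$.

The projection $K(\Sigma)\to v$ is a class in $H^{q+1}(B,\Sigma;v)$. Its image in $H^{q+1}(B;v)$ is again $\kappa$, since both projections factor through $K$ of the standard trace. Let
$$u'\in H^q(\Sigma;v)\cong H^{q+1}(X',\Sigma;v)$$
be its pullback. The class $u'\cap[\Sigma]$ maps to $\pm\kappa\cap[X']_B$.

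For $z\in K(\Sigma)$, the difference $d_*z-z$ is the image of the suitably oriented cylinder $\partial z\times I\in H_{q+1}(X',\Sigma)$. So its projection to $v$ is $\langle u',\partial z\rangle$. Take $u$ to be the component of $u'$ in $H^q(M;v)$. The dual of the other component is carried by $W_g$, and maps to zero in $B$.

Under the extra hypotheses, $v\to v^*$ is injective. So $a$ determines its adjoint $b$, and then $s$ is determined by Lemma 4.1. ∎

**Example 5.2.** Kreck's obstruction is not injective on $\mathcal W(M,\bar\nu)$. Let $q\geq4$ be even and $M'=S^q\times S^q$. Form $B'$ by attaching a $(q+1)$-cell to $M'$ along $e+6f$, and give it the trivial bundle. Then $v(M')$ is infinite cyclic on a generator $x$ with $\mu(x)=6$.

The triple $(5,5,-\{x,x\})$ is a boundary isomorphism. Its complement $E$ is even and unimodular, of rank $2r$ and signature zero, so its index vanishes. It is therefore realised by a bordism $W'$ starting at $M'$.

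Now consider $M=M'\#M'$ over $B'\vee B'$. Perform $W'$ on the first summand, or on the second. The two resulting bordisms are interchanged by a symmetry of $B'\vee B'$, so they have the same obstruction in Kreck's monoid. Their components $a$ are $\operatorname{diag}(5,1)$ and $\operatorname{diag}(1,5)$. The maps of finite rank are the matrices divisible by $12$, and $\operatorname{Aut}(v(M))$ consists of signed permutation matrices. Hence the two bordisms are distinct in $\mathcal W(M,\bar\nu)$.

### 5.3. Finite fundamental groups

*Proof of Corollary 1.2.* Take $B$ to be the normal $(q-1)$-type of $M$. Let $R\subseteq v$ be the kernel of the adjoint of $\lambda$. It embeds, by $\mu$, in the finite group $\ker(Q_\varepsilon(\Lambda)\to\Lambda)$. The quotient $v/R$ is a torsion-free subquotient of $H_q(M)$. So $v$ is a finitely generated abelian group with torsion subgroup $R$.

We claim that only finitely many forms $v'$ have $\hat\ell(v,v')\neq\emptyset$. The coefficient of $1\in\pi$ in $\lambda$ is a nondegenerate integral form on $v'$ modulo torsion, with the same rank and determinant as for $v$. So there are finitely many possibilities for the abelian group $v'$ with its integral form.

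The automorphisms preserving this form up to sign form an extension of an arithmetic group by a finite group. Such a group has finitely many conjugacy classes of finite subgroups [Bor63]. Thus there are finitely many actions of $\pi$ up to conjugacy. The action determines $\lambda$, and leaves finitely many choices for $\mu$. This proves the claim.

For each such $v'$, the set $\operatorname{Iso}(\partial v,\partial v')$ is finite. Indeed, over $\mathbb Q[\pi]$ both forms are nonsingular and projective. So the maps of finite rank have finite index in $\operatorname{Hom}(v,v')$, and $\operatorname{sym}$ has finite kernel. Up to homotopy this leaves finitely many $a$. Each $a$ determines $b$ up to the finite group $\operatorname{Hom}(v',R)$, and these determine $s$ up to $\ker(\operatorname{sym})$.

By Theorem 1.1, $\mathcal S^{\rm st}(M,\bar\nu)/L_{2q+1}(\Lambda)$ is finite. Hence $\mathcal S_h^{\rm st}(M)$ is finite.

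Suppose that $M$ is orientable. The group $L^s_{2q+1}(\Lambda)$ is finite [Wal76]. The torsion $\tau$ of an isometry of $\mathbb H^g$ satisfies $\tau+\bar\tau=0$. The group $\operatorname{Wh}(\pi)$ is finitely generated, and its involution is trivial modulo torsion [Mil66, Section 6]. So $L_{2q+1}(\Lambda)$ is finite, and therefore so is $\mathcal S^{\rm st}(M)$. ∎

## 6. Extended symmetric forms

In this section we prove Theorems 1.4 and 1.5. The main step is to show that, under the hypotheses of Theorem 1.4, the boundary isomorphism of any bordism is homotopic to the one induced by any isometry of extended forms.

### 6.1. Proof of Theorem 1.4

We assume the hypotheses of the theorem throughout this subsection.

**Lemma 6.1.** *For every smoothing $M$, the module $\bar H(M)$ is finitely generated and projective, and $\lambda$ is nonsingular on it. The map $\bar\nu_*$ induces a surjection $\bar H(M)\to Q$.*

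*Proof.* Give $B$ a cell structure with finite $q$-skeleton. Let $A$ be the finite projective complex
$$\operatorname{im}\big(C_q(B)\to C_{q-1}(B)\big)\hookrightarrow C_{q-1}(B)\to\dots\to C_0(B),$$
concentrated in degrees at most $q$. Then $H_i(A)=0$ for $i\geq q$, and the map $C_*(M)\to C_*(B)\to A$ is a homology isomorphism below degree $q$. So this map has a homotopy section.

By duality, $A^{2q-*}\to C_*(M)$ is split injective up to homotopy. The composite $A^{2q-*}\to A$ is null-homotopic, because its source lies in degrees at least $q$. Therefore
$$C_*(M)\simeq A\oplus A^{2q-*}\oplus P$$
for a finite projective complex $P$. It has no homology below degree $q$ and, by duality, no cohomology above degree $q$. So we may take $P$ to be a finitely generated projective module in degree $q$.

Thus $H_q(M)=H^q(A)\oplus P$. We have $H^q(A)^*=H_q(A)=0$. So $H^q(A)$ lies in the radical of $\lambda$, and it maps to zero in the projective module $Q$. Evaluation $H^q(M)\to H_q(M)^*=P^*$ is onto. Hence the adjoint $P\to P^*$ of $\lambda$ is onto, and being self-dual it is an isomorphism. So $\bar H(M)\cong P$. Finally, $\bar\nu_*$ is onto because $\bar\nu$ is $q$-connected. ∎

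Put $\bar K(M)=\ker(\bar H(M)\to Q)$. This is a direct summand of $\bar H(M)$ and a quotient of $K(M)$. Since $\lambda$ determines $\mu$, it is a quadratic module, and $v(M)$ is its quotient by the radical.

For a trace $T\colon\Sigma\to N$, the sequences in the proof of Lemma 3.1 map to exact sequences
$$F\to H_q(\Sigma)\to H_q(T)\to0,\qquad 0\to H_q(N)\to H_q(T)\to F^*.$$
The hyperbolic pairs in $K(\Sigma)$ therefore split $\bar H(\Sigma)$ as $\bar H(N)\oplus\mathbb H^g$, compatibly with the maps to $Q$. So a presentation of a bordism $W\colon N\to N'$ with $\chi(N)=\chi(N')$ gives an isometry over $Q$,
$$\Phi\colon\bar H(N)\oplus\mathbb H^g\to\bar H(N')\oplus\mathbb H^g.\tag{6.2}$$
Its restriction to $\bar K(N)_g$ induces a representative of $\widehat\Theta(W)$. Wall realisation preserves the homotopy type over $B$, so the map in Theorem 1.4 is well defined.

*Surjectivity.* We argue as in [HK88, Lemma 4.1] and [CCPS24, Chapter 10]. An element of $\mathcal S^{\rm st}(\bar\lambda(M,\bar\nu))$ is the orthogonal complement in $\bar H(M\#W_g)$ of $g$ orthogonal hyperbolic pairs lying in $\bar K(M\#W_g)$. Lift the pairs to $K(M\#W_g)$ and do surgery on their first members. The result is a smoothing with the required extended form.

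*Injectivity.* Let $N$ and $N'$ represent elements of $\mathcal S^{\rm st}(M,\bar\nu)$, and let $\iota\colon\bar H(N)\to\bar H(N')$ be an isometry over $Q$. Choose a bordism $W\colon N\to N'$, and let $\Phi$ be as in (6.2). Write $\operatorname{pr}$ for the projections that kill $\mathbb H^g$, and define
$$a=\operatorname{pr}\Phi|_{\bar H(N)},\qquad b=\operatorname{pr}\Phi^{-1}|_{\bar H(N')},\qquad s=\sum_i\{\operatorname{pr}\Phi^{-1}f_i,\ \operatorname{pr}\Phi^{-1}e_i\}\in D(\bar K(N)).$$
The maps $a$ and $b$ are adjoint and commute with the maps to $Q$. Moreover
$$ba+\operatorname{sym}(s)=1\quad\text{on all of }\bar H(N).\tag{6.3}$$
Restricted to $\bar K(N)$ and $\bar K(N')$, the triple is a boundary isomorphism. Modulo radicals it represents $\delta\widehat\Theta(W)$.

The map $\iota-a$ has image in $\bar K(N')$, and its adjoint $\iota^{-1}-b$ has image in $\bar K(N)$. Since $\bar K(N')$ is a summand of the nonsingular module $\bar H(N')$, there are $y_i\in\bar K(N')$ and $z_i\in\bar H(N')$ such that $\sum y_iz_i^*$ is the identity on $\bar K(N')$. Hence
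$$\iota-a=\sum_iy_ix_i^*,\qquad\text{where }x_i=(\iota^{-1}-b)z_i\in\bar K(N).$$

Perform the moves (4.3) with these $x_i$ and $y_i$, using the same formulas on all of $\bar H(N)$ and $\bar H(N')$. They preserve adjointness, and they preserve (6.3) by the calculation (4.4). At the end $a=\iota$, and so $b=\iota^{-1}$. Thus $\operatorname{sym}(s)=0$ on $\bar H(N)$.

By Lemma 4.1, $s$ vanishes in $D(\bar H(N))$. It therefore vanishes in the summand $D(\bar K(N))$. So $\delta\widehat\Theta(W)=\delta[h]$, where $h\colon v(N)\to v(N')$ is induced by $\iota$.

By Theorem 4.6 there is $\alpha\in L_{2q+1}(\Lambda)$ with $\alpha_{v(N')}\circ\widehat\Theta(W)=[h]$. By Theorem 1.3(2), the union of $W$ with the Wall realisation of $\alpha$ is bordant to an $s$-cobordism. Hence $N\cong\alpha N'$. ∎

### 6.2. Proof of Theorem 1.5

Let $M=M_{a,b}$, let $m=ab$, and let $B$ be the normal $(2k-1)$-type of $M$. The following facts are proved in [CCPS24, Section 9.2]:

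- $H_{2k-1}(B)=0$ and $Q=H_{2k}(B)\cong\Lambda$;
- $H_{2k}(M)\cong\mathbb H$;
- $\bar\nu_*=\lambda(z,-)$ for a vector $z$ with $\lambda(z,z)=2m$.

The ring $\Lambda=\mathbb Z[x^{\pm1}]$ has global dimension two, so the module of $(2k-1)$-cycles of $B$ is projective. It equals the module of boundaries. So Theorem 1.4 applies.

In [CCPS24], an isometry of extended forms may act on $Q$ by an automorphism. This gives the same isometry classes, because every automorphism of $Q$ is multiplication by some $\pm x^i$, and that is an isometry of every form. Consider the maps
$$\mathcal S^{\rm st}(M,\bar\nu)/L_{4k+1}(\Lambda)\to\mathcal S_+^{\rm st}(M)/L_{4k+1}(\Lambda)\to\mathcal S_{h,+}^{\rm st}(M)\to\mathcal S^{\rm st}(\bar\lambda(M,\bar\nu)).$$
The last two are defined in [CCPS24, Section 1.4]. The first is onto by the construction in [CS11, Lemma 2.2], and the second is onto by definition. The composite is a bijection by Theorem 1.4. So all three maps are bijections.

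It remains to compute the last set. Finitely generated projective $\Lambda$-modules are free [Lam06, Chapter V]. An element of the set is therefore a pair $(H,z)$, where $H$ is an even form of rank two and determinant $-1$, and $z$ is a unimodular vector with $\lambda(z,z)=2m$. Extend $z$ to a basis $(z,y)$. The Gram matrix is
$$\begin{pmatrix}2m&u\\ \bar u&s+\bar s\end{pmatrix},\qquad\text{with}\quad \bar uu=1+2m(s+\bar s).$$
It is determined by $u$. The other choices of $y$ are $\pm yx^i+zd$, and they replace $u$ by $\pm ux^i+2md$. This gives an injection into $U_m/\{\pm x^i\}$.

Conversely, an element of $U_m$ defines a pair $(H,z)$ by the matrix above. Add a hyperbolic plane $(e,f)$, and choose $y'\in H$ with $\lambda(y',z)=1$. A transvection at $(e,f)$ with vector $-y'$ sends $z$ to $z+e$. The transvection at $(f,e)$ with vector $-z$ and $c=m$ sends $z+e$ to $e+fm$. Hence
$$(H,z)\oplus(\mathbb H,0)\cong(H,0)\oplus(\mathbb H,e+fm).$$
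At $x=1$ the form $H$ has rank two and determinant $-1$, so its signature is zero. The group $L_0(\mathbb Z[\mathbb Z])\cong\mathbb Z$ is detected by this signature [Sha69], so $H$ is stably hyperbolic. Thus all the pairs $(H,z)$ are stably isometric to one another, and in particular to $\bar\lambda(M,\bar\nu)$. ∎

**Remark 6.4.** The elements $1+m(x^j-x^{-j})$, for $j\geq1$, lie in $U_m$: take $s=\frac m2(1-x^{2j})$. They are distinct modulo $\pm x^i$. So every $M_{a,b}$ has infinite homotopy stable class, and not only those singled out in [CCPS24].
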